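\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\bG{{\mathbf G}}\def\sH{{\mathsf H}}\def\sU{{\mathsf U}}
\def\a{{\mathfrak a}}\def\g{{\mathfrak g}}\def\k{{\mathfrak k}}
\def\p{{\mathfrak p}}\def\m{{\mathfrak m}}\def\Sie{{\mathfrak S}}
\def\CA{{\cal A}}\def\CB{{\cal B}}\def\CC{{\cal C}}\def\CD{{\cal D}}
\def\CE{{\cal E}}\def\CF{{\cal F}}\def\CK{{\cal K}}\def\CM{{\cal M}}
\def\CN{{\cal N}}\def\CQ{{\cal Q}}\def\CR{{\cal R}}
\def\Ga{\Gamma}\def\bs{\backslash}
\def\Hom{{\rm Hom}}\def\Ext{{\rm Ext}}\def\AV{{\rm AV}}\def\SL{{\rm SL}}
\def\ad{{\rm ad}\,}\def\hgt{{\rm ht}}\def\aut{{\rm aut}}\def\umg{{\rm umg}}
\def\Re{{\rm Re}\,}\def\Im{{\rm Im}\,}
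\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\Large\sc Cohomology of arithmetic groups with hyperfunction\\[2pt]
coefficients and the higher Koecher principle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\sc Abstract.}
The cohomology of a congruence group with coefficients in the maximal
globalization of a Harish-Chandra module is shown to be given by
automorphic forms up to the first degree in which it is infinite
dimensional. This degree is bounded from below in terms of the associated
variety. As a result we get a common extension of the Borel conjecture and
of the Koecher principle, and a formula for multiplicities in terms of
ordinary group cohomology.

\medskip
Mathematics Subject Classification: 11F75, 22E41, 35A27
\end{quote}

\section*{Introduction}

Let $\bG$ be the restriction of scalars to $\Q$ of a simply connected,
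absolutely almost simple, isotropic group over a number field $F$. Let
$G=\bG(\R)$, let $K$ be a maximal compact subgroup, and let
$\Ga\subset\bG(\Q)$ be a torsion-free congruence subgroup. With finite
dimensional coefficients the cohomology of $\Ga$ is computed by automorphic
forms. This is the Borel conjecture, proved by Franke \cite{F}. In this
paper we take as coefficients the maximal globalization $V^{\max}$ of an
arbitrary Harish-Chandra module $V$. For an irreducible unitary
representation $\pi$ this is the space $\pi^{-\omega}$ of hyperfunction
vectors.

Motivated by the Patterson conjecture and the Lewis correspondence
\cite{LZ}, Deitmar and Hilgert \cite{DH} expressed the multiplicity
$N_\Ga(\pi)$ of a principal series representation in $L^2(\Ga\bs G)$
through cohomology with such coefficients. They start from the isomorphism
\begin{equation}\label{gelfand}
H^p(\Ga,V^{\max})\ \cong\ \Ext^p_{\g,K}(\tilde V,C^\infty(\Ga\bs G)),
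\end{equation}
where $\tilde V$ is the dual Harish-Chandra module (see also
\cite{BO,KS}). There is no growth condition on the right, and they point
out that the usual argument for imposing one breaks down. So they work with
a separately defined cuspidal cohomology, and ask when it injects into the
ordinary one. Let $\CA$ be the space of automorphic forms on $\Ga\bs G$.
Then (\ref{gelfand}) gives a map
$$
\iota^p\colon\ H^p_\aut(\Ga,V):=\Ext^p_{\g,K}(\tilde V,\CA)\
\longrightarrow\ H^p(\Ga,V^{\max}).
$$
Its source is finite dimensional and contains the cuspidal cohomology as a
direct summand. We want to know when it is bijective.

For $p=0$ bijectivity means that moderate growth is automatic. For
holomorphic forms this is the Koecher principle \cite{Ko}. Miatello and
Wallach \cite{MW} conjectured it in general in higher rank and proved it
for products of real hyperbolic spaces; see \cite{MT,N} for further
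results. For $p>0$ and infinite dimensional $V$, the only comparison theorem
in higher rank known to us is the holomorphic one of Lan \cite{L}, combined
with \cite{Su}. The descriptions of cusp forms by parabolic cohomology in
\cite{BLZ,BCMP} concern rank one. One consequence of our main result reads
as follows.

\begin{theorem}\label{units}
Let $s$ be the number of archimedean places of $F$ and $r$ the real rank
of $G$. Let $\pi$ be a spherical unitary principal series representation.
\begin{enumerate}
\item[\rm(i)] For every Harish-Chandra module $V$ the map $\iota^p$ is
bijective for $p<s-1$ and injective for $p=s-1$.
\item[\rm(ii)] If all automorphic forms on $\Ga\bs G/K$ with the
eigenvalues of $\pi$ are cuspidal, then
$$
\dim H^p(\Ga,\pi^{-\omega})=\binom rp N_\Ga(\pi),\qquad p<s-1.
$$
\item[\rm(iii)] If $r=s$, as for Hilbert modular groups, and $\pi$ occurs
in the cuspidal spectrum, then $H^{s-1}(\Ga,\pi^{-\omega})$ is infinite
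dimensional and $\iota^s$ is not injective.
\end{enumerate}
\end{theorem}

In general the range depends on the size of $V$. Let $\g=\k\oplus\p$ be the
complexified Cartan decomposition and identify $\p$ with its dual by the
Killing form. Choose $K$ so that the real form $\p_\R$ contains the Lie
algebra $\a_0$ of a maximal $\Q$-split torus. Let $\AV\subset\p$ be the
associated variety of $\tilde V$. It is a $K$-stable cone of nilpotent
elements. For $\zeta\in\AV$ let $N_\zeta\subset\p$ be the space of gradients
at $\zeta$ of the polynomials vanishing on $\AV$. We define the
\emph{Levi rank} of $V$ by
$$
q(V)=\min\big\{\dim\,[\Re\zeta,N_\zeta]\ :\ 0\ne\zeta\in\AV,\
\Re\zeta\in\a_0\big\},
$$
with $\min\emptyset=\infty$. Our main result is this.

\begin{theorem}\label{main}
For every Harish-Chandra module $V$ the map $\iota^p$ is bijective for
$p<q(V)-1$ and injective for $p=q(V)-1$. In particular, the cuspidal
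cohomology injects into $H^p(\Ga,V^{\max})$ for $p<q(V)$.
\end{theorem}

For finite dimensional $V$ one has $q(V)=\infty$, and the statement is the
Borel conjecture. For highest weight modules $q(V)$ is at least the
codimension of the boundary in the Baily--Borel compactification. This gives
the range of Lan's theorem, which is sharp \cite[\S9]{L}. For
$\Ga\subset\SL_n(\Z)$ and the hyperfunction sections of a homogeneous line
bundle on ${\mathbb P}^{n-1}(\R)$, the cohomology is automorphic in all
degrees $p<n-2$.

Part of the proof is a statement without any restriction on the degree.
Let $\T$ be the tensor product of the spherical Hecke algebras at all primes
outside a large enough finite set. It acts on the complexes computing both
sides of $\iota^p$.

\begin{theorem}\label{hecke}
Let $V$ be any Harish-Chandra module.
\begin{enumerate}
\item[\rm(i)] For every character $\lambda$ of $\T$, the map of complexes
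which induces $\iota^\bullet$ becomes a quasi-isomorphism after applying
$R\Hom_\T(\C_\lambda,\cdot)$.
\item[\rm(ii)] Let $c\le\infty$ be the first degree in which
$H^\bullet(\Ga,V^{\max})$ is infinite dimensional. Then $\iota^p$ is
bijective for $p<c$. If $c<\infty$, then $\iota^c$ is injective, and its
image is the set of $\T$-finite classes.
\end{enumerate}
\end{theorem}

That a finiteness condition at a finite place forces moderate growth of a
function goes back to Averbuch \cite{Av}; Theorem \ref{hecke} is a
cohomological version of this. It reduces Theorem \ref{main} to a
finiteness statement, which we get from pseudoconcavity. That method is due
to Andreotti and Grauert \cite{AG}. It was applied to Hermitian arithmetic
quotients by Borel \cite{B} and extended to elliptic systems by Kashiwara and
Kawai \cite{KK,Kaw}. We use Franke's theorem and do not reprove it.

Some questions remain. We do not determine $c$ in general. For the full
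principal series of $\SL_n(\R)$ the Levi rank is $1$, so that only Theorem
\ref{hecke} has content there. In particular we do not decide the
Miatello--Wallach conjecture for simple groups. Is there a formula for $c$
which takes the singularities of $\AV$ into account? One would also like to
describe the first infinite dimensional group by principal parts, as for
weak Maass forms.

\section{The modular group}

This section is not used later. It shows the mechanism of Theorem
\ref{hecke} for $\Ga=\SL_2(\Z)$. If $\pi$ has Laplace eigenvalue $\mu$, then
$H^0(\Ga,\pi^{-\omega})$ and $H^1(\Ga,\pi^{-\omega})$ are the kernel and
cokernel of $\Delta-\mu$ on all smooth $\Ga$-invariant functions on the
upper half plane. The kernel contains the weak Maass forms and is infinite
dimensional. The cokernel is zero, although every cusp form gives a non-zero
class in $H^1_\aut$. So here $c=0$.

For a prime $\ell$ and a function $f$ of period one put
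$$
\sU f(z)=\frac1\ell\sum_{b\ {\rm mod}\ \ell}f\Big(\frac{z+b}\ell\Big),\qquad
Tf(z)=f(\ell z)+\ell\,\sU f(z).
$$
Then $\sU(T-\lambda)=1-\lambda\sU+\ell\sU^2$. If $(T-\lambda)f=u$, it
follows that
$$
f=\sU u+(\lambda\sU-\ell\sU^2)f .
$$
The last term involves only values of $f$ lower down in the cusp. By
iteration, $f$ has moderate growth if $u$ has. In higher degrees this left
inverse has to be replaced by a homotopy, which needs one more prime for
each degree. In higher $\Q$-rank there is an operator $\sU$ for every
maximal parabolic subgroup, and the homotopies have to be patched.

\section{Growth conditions and reduction theory}

Put $X=G/K$ and $Y=\Ga\bs X$. Let $\CE$ be the space of smooth $K$-finite
functions on $\Ga\bs G$, let $\CE_\umg$ be the subspace of functions of
uniform moderate growth, and put
$$
\CQ=\CE/\CE_\umg .
$$
Since $U(\g)$ is noetherian, $\tilde V$ has a projective resolution by
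modules $U(\g)\otimes_{U(\k)}W_p$ with finite dimensional $K$-modules $W_p$.
For a $(\g,K)$-module $M$ the complex $C^p(M)=\Hom_K(W_p,M)$ computes
$\Ext^\bullet_{\g,K}(\tilde V,M)$.

\begin{lemma}\label{franke}
The inclusion $C^\bullet(\CA)\subset C^\bullet(\CE_\umg)$ is a
quasi-isomorphism, and the cohomology groups are finite dimensional.
\end{lemma}

\prf
Let $J\subset Z(\g)$ be an ideal of finite codimension which kills
$\tilde V$, and let ${\rm Fin}_J$ be the functor of vectors killed by a power
of $J$. It preserves injectives, and by Franke's theorem its higher derived
functors vanish on $\CE_\umg$ (\cite[\S4 and Theorem 16]{F}; see also
\cite[\S5]{Su}). Hence $\CE_\umg$ may be replaced by
$\CA_J={\rm Fin}_J\CE_\umg$. This is a direct summand of $\CA$, and the
complement does not contribute. In each $K$-type of $\CA_J$ the subspace
killed by $J$ is finite dimensional, by Harish-Chandra's finiteness theorem.
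So $C^p(\CA_J)$ is an artinian $Z(\g)$-module. The cohomology is artinian and
killed by $J$, hence finite dimensional.
\qed

We get an exact sequence of $\T$-modules
\begin{equation}\label{les}
H^{p-1}(C^\bullet(\CQ))\to H^p_\aut(\Ga,V)\stackrel{\iota^p}{\to}
H^p(\Ga,V^{\max})\to H^p(C^\bullet(\CQ))\to H^{p+1}_\aut(\Ga,V).
\end{equation}

By strong approximation $\Ga\bs G=\bG(\Q)\bs\bG(\A)/K_f$ for a compact open
subgroup $K_f$. Fix a minimal rational parabolic subgroup $P_0$ with split
component $\a_0$, and a maximal compact subgroup of $\bG(\A)$ in good
position with archimedean part $K$. We may assume that it contains $K_f$.
Indeed, Theorems \ref{depth} and \ref{finite} below descend from a normal
subgroup of finite index by taking invariants. Let $\sH\colon\bG(\A)\to\a_0$
be the Iwasawa projection.

Let $\alpha_1,\dots,\alpha_n$ be the simple roots, $P_1,\dots,P_n$ the
corresponding maximal parabolic subgroups, and $\varpi_1,\dots,\varpi_n$ the
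fundamental weights. The root system is irreducible. Define $e\in\a_0$ by
$\alpha_i(e)=1$ for all $i$, and scale the $\varpi_i$ so that
$\varpi_i(e)=1$. The function $u_i=\varpi_i\circ\sH$ is left
$P_i(\Q)$-invariant.

By reduction theory \cite[I.2]{MoW} there is a $t_0$ such that
$$
\Sie=\{g\in\bG(\A):\alpha_i(\sH(g))>-t_0\ \hbox{for all }i\}
$$
meets every $\bG(\Q)$-orbit, and sets on which $\sH$ is bounded are
relatively compact modulo $\bG(\Q)$. There are $C,\kappa>0$ such that for
$g\in\Sie$ and $\gamma\in\bG(\Q)$,
\begin{equation}\label{gap}
\begin{array}{ll}
u_i(\gamma g)\le u_i(g)+C,&\\[2pt]
u_i(\gamma g)\le u_i(g)-\kappa\,\alpha_i(\sH(g))+C&
\hbox{if }\gamma\notin P_i(\Q).
\end{array}
\end{equation}
To recall the reason, let $\gamma$ lie in the Bruhat cell of $w$. Then
$\sH(\gamma g)=w\sH(g)+\sH(wx)$ with $x$ in the adelic unipotent radical of
$P_0$, and $\varpi_i(\sH(wx))$ is bounded above. Moreover
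$\varpi_i-w^{-1}\varpi_i$ is a non-negative combination of simple roots, in
which $\alpha_i$ occurs unless $\gamma\in P_i(\Q)$.

Put $\bar u_i(g)=\sup_\gamma u_i(\gamma g)$, define $\bar\sH(g)\in\a_0$ by
$\varpi_i(\bar\sH(g))=\bar u_i(g)$, and put
$$
a_i=\alpha_i\circ\bar\sH,\qquad \hgt=\max_i\bar u_i .
$$
These are Lipschitz functions on $Y$. Like $\sH$, they change by a bounded
amount under right translation by a compact subset of $\bG(\A)$. By
(\ref{gap}), $\bar\sH-\sH$ is bounded on $\Sie$. So $\hgt$ and $\max_ia_i$
tend to $+\infty$ at infinity in $Y$. A function $f\in\CE$ lies in
$\CE_\umg$ if and only if for some $b$ one has $Df=O(e^{b\,\hgt})$ for all
$D\in U(\g)$. We call $g$ \emph{$i$-reduced} if $u_i(g)=\bar u_i(g)$.

\begin{lemma}\label{sheet}
Let $\Omega\subset\bG(\A)$ be compact. If $a_i(g)$ is large enough, then the
$i$-reduced elements of $\bG(\Q)g$ form a single $P_i(\Q)$-coset. This coset
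contains $\bG(\Q)g\cap\Sie$, and its right translates by elements of
$\Omega$ are $i$-reduced.
\end{lemma}

\prf
We may take $g\in\Sie$. By (\ref{gap}) the value of $u_i$ on $P_i(\Q)g$
exceeds its value on any other coset by at least $\kappa a_i(g)-C'$.
Translation by $\Omega$ changes all these values by a bounded amount.
\qed

\section{Hecke operators}

Call a prime $\ell$ \emph{good} if it occurs in $\T$, the group $\bG$ splits
over $\Q_\ell$, the subgroups chosen above have good reduction at $\ell$, and
$K_\ell=\bG(\Z_\ell)$ is a direct factor of $K_f$. There are infinitely many
good primes by Chebotarev's theorem. Fix a character $\lambda$ of $\T$. For
good $\ell$ let $T_{\ell,1},\dots,T_{\ell,r_\ell}$ generate the kernel
$\m_\ell$ of $\lambda$ on the Hecke algebra $\T_\ell$ at $\ell$.

For a finite set $\Sigma$ of good primes and a $\T$-module $M$ let
$$
\CK^\bullet(M)=\Big(\bigotimes_{\ell\in\Sigma}
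{\textstyle\bigwedge^\bullet}\C^{r_\ell}\Big)\otimes M,\qquad
d=\sum_{\ell\in\Sigma} d_\ell,
$$
be the Koszul cochain complex of all these operators. The central result of
this section is the following.

\begin{theorem}\label{depth}
The complex $\CK^\bullet(\CQ)$ is exact in degrees $p<|\Sigma|-1$.
\end{theorem}

We first draw the conclusion.

\medskip\noindent{\bf Proof of Theorem \ref{hecke}: }
The module $M=C^j(\CQ)$ is a direct summand of a finite sum of copies of
$\CQ$. So $R\Hom_\T(\C_\lambda,\CK^\bullet(M))$ has no cohomology below degree
$|\Sigma|-1$. Since the $T_{\ell,k}$ kill $\C_\lambda$, this complex contains
$R\Hom_\T(\C_\lambda,M)$ as a direct summand. As $\Sigma$ is arbitrary, we get
$R\Hom_\T(\C_\lambda,C^\bullet(\CQ))=0$. With Lemma \ref{franke} this gives
(i).

It follows that the lowest non-zero cohomology group of $C^\bullet(\CQ)$, if
there is one, contains no eigenvector of $\T$. So it contains no non-zero
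finite dimensional submodule. By (\ref{les}), $H^p(C^\bullet(\CQ))$ is finite
dimensional for $p<c$. It therefore vanishes for $p<c$, and has no non-zero
$\T$-finite vector for $p=c$. Now (ii) follows from (\ref{les}).
\qed

For the proof of Theorem \ref{depth} we use Hecke operators with variable
coefficients. Let $\CR$ be the algebra of operators on
$C^\infty(\bG(\A)/K_f)$ of the form
$$
Af(g)=\sum_{\omega}c_\omega(g)f(g\omega).
$$
Here $\omega$ runs over a finite subset of $\bG(\A_f)/K_f$. The $c_\omega$
are smooth in the archimedean variable and right $K$-invariant, and
$Dc_\omega$ is bounded for each $D\in U(\g)$. The operator determines its
coefficients. We call it \emph{equivariant} under a subgroup of $\bG(\Q)$ if
it commutes with left translations by that subgroup. The
$\bG(\Q)$-equivariant operators, among them $\T$, act on $\CE$, $\CE_\umg$
and $\CQ$.

We say that $A$ has \emph{order $\le b$ at $g$} if
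$$
c_\omega(g)\ne0\quad\Longrightarrow\quad \hgt(g\omega)\le\hgt(g)+b .
$$
It has order $\le b$ \emph{in the $i$-th cusp} if this holds for all
$i$-reduced $g$ with $a_i(g)$ large enough. Every $A\in\CR$ has bounded
order. By Lemma \ref{sheet}, bounds for the order in the $i$-th cusp add under
composition. We use the same terms for matrices over $\CR$.

\begin{lemma}\label{neumann}
Let $E$ be a $\bG(\Q)$-equivariant square matrix over $\CR$ which has order
$\le-1$ outside a compact subset of $Y$. Then $1-E$ is bijective on vectors
with entries in $\CQ$.
\end{lemma}

\prf
Multiplying $E$ by a cutoff function which is $1$ near infinity does not
change its action on $\CQ$. So we may assume that the order is $\le-1$
everywhere. As $\hgt$ is bounded below, the series $\sum E^j$ is locally
finite, and $1-E$ is bijective over $\CE$.

It remains to show that $f$ has uniform moderate growth if $f-Ef$ has, say
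with exponent $b_0$. Fix a basis of $\g$. Let $\beta_k(t)$ be the maximum of
$|Df|$ on $\{\hgt\le t\}$, taken over the monomials $D$ of degree $k$. The
Leibniz rule gives
$$
\beta_k(t)\le C_0\,\beta_k(t-1)+C_k\sum_{j<k}\beta_j(t-1)+C_ke^{b_0t},
$$
where $C_0$ depends only on $E$. Choose $b\ge b_0$ with $e^{b}\ge2C_0$. By
induction on $k$ we get $\beta_k(t)=O(e^{bt})$ for every $k$.
\qed

The next lemma generalizes the identity of Section 1. It is a weak form of
the factorization of Hecke polynomials over parabolic Hecke algebras, due to
Andrianov \cite{An} for the symplectic group.

\begin{lemma}\label{factor}
Fix $i$ and a good prime $\ell$. There are $P_i(\Q)$-equivariant operators
$\sU,A_1,\dots,A_{r_\ell}\in\CR$ and a polynomial $Q$ with $Q(0)=1$ such that
$$
Q(\sU)=\sum_kA_kT_{\ell,k}.
$$
These operators involve only translations at $\ell$, and their coefficients
depend only on $g_\ell$. There are $C,\kappa>0$ such that for every $j\ge0$
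the operator $\sU^j$ has order $\le C-\kappa j$ in the $i$-th cusp.
\end{lemma}

\prf
Write $P=P_i=LN$. Let $\mu$ be a rational cocharacter of the split center of
$L$ with $\alpha_i(\mu)>0$. On smooth representations of $\bG(\Q_\ell)$ put
$$
Uv=\int_{N(\Z_\ell)}x\,\mu(\ell)\,v\,dx ,
$$
where the measure has mass one. This preserves the $P(\Z_\ell)$-fixed
vectors. Let $I\subset K_\ell$ be the Iwahori subgroup attached to a Borel
subgroup of $P$ which contains $\mu$. By the Iwahori factorization, $U$ acts
on $I$-fixed vectors as a non-zero multiple of the double coset
$I\mu(\ell)I$. We use two standard facts \cite{HKP}: such a double coset is
invertible in the Iwahori--Hecke algebra, and this algebra is finite over its
center, which is isomorphic to $\T_\ell$.

Let $\Pi=C_c(\bG(\Q_\ell)/K_\ell)$, with spherical generator $v_0$. By these
facts $(\Pi/\m_\ell\Pi)^I$ is finite dimensional, and $U$ is invertible on
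it. So there is a polynomial $Q$ with $Q(0)=1$ such that
\begin{equation}\label{universal}
Q(U)v_0=\sum_k\beta_kT_{\ell,k}v_0,
\end{equation}
where the $\beta_k$ are finite linear combinations of group elements. The
left side is $P(\Z_\ell)$-fixed. After averaging we may assume that the
$\beta_kv_0$ are $P(\Z_\ell)$-fixed too. By the universal property of $\Pi$,
(\ref{universal}) holds for any $K_\ell$-fixed vector of any smooth
representation. We apply it to right translation of functions on $\bG(\A)$.

For $\beta=U^j$ or $\beta=\beta_k$ define
$$
[\beta]f(g)=(\beta f)(p),\qquad\hbox{where }p\in gK_\ell
\hbox{ and }p_\ell\in P(\Q_\ell).
$$
Such a $p$ exists and is unique up to $P(\Z_\ell)$. So $[\beta]$ is a well
defined $P(\Q)$-equivariant element of $\CR$ involving only the place $\ell$.
As $U$ translates only by elements of $P(\Q_\ell)$, we have $[U^j]=[U]^j$.
The identity of the lemma follows with $\sU=[U]$ and $A_k=[\beta_k]$.

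Since $\mu$ is central in $L$, we have
$\sH(px\mu(\ell))=\sH(p)-(\log\ell)\mu$ for $x\in N(\Z_\ell)$. Thus
$\sU^jf(g)$ involves only values of $f$ at points $g'$ with
$$
\sH(g')=\sH(g)-j(\log\ell)\mu .
$$
Let $g$ be $i$-reduced with $a_i(g)$ large in terms of $j$. By Lemma
\ref{sheet} and equivariance we may assume $g\in\Sie$. Then $g'\in\Sie$,
because $\alpha_k(\mu)=0$ for $k\ne i$. On $\Sie$ the difference
$\hgt-\max_ku_k$ is bounded. Finally $\varpi_k(\mu)>0$ for all $k$, because
the root system is irreducible. This gives the bound on the order.
\qed

\noindent{\bf Proof of Theorem \ref{depth}: }
Write $\Sigma=\{\ell_1,\dots,\ell_m\}$. Let $\nu$ be a positive integer, to be
chosen later. Below, $C$ and $\kappa$ denote positive constants independent
of $\nu$. The threshold implicit in the words ``in the $i$-th cusp'' may
depend on $\nu$.

First fix $i$. For $\ell\in\Sigma$ take $\sU,A_k,Q$ from Lemma \ref{factor},
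and choose a polynomial $S$ with $S(x)Q(x)\equiv1$ mod $x^\nu$. On the
$\ell$-th factor of the Koszul complex define a map $h_\ell$ from degree one
to degree zero by
$$
h_\ell\big((f_k)_k\big)=S(\sU)\sum_kA_kf_k,
$$
and let it be zero in the other degrees. Extend it to $\CK^\bullet$ by the
sign rule. It has order $\le C$ in the $i$-th cusp. Operators at different
primes commute, so $h_\ell$ anticommutes with $d_{\ell'}$ for $\ell'\ne\ell$.
Hence the chain map
$$
\rho_\ell=1-dh_\ell-h_\ell d=1-d_\ell h_\ell-h_\ell d_\ell
$$
preserves the degree in each factor. It has order $\le C$ in the $i$-th cusp.
Where the $\ell$-th degree is zero it equals $1-S(\sU)Q(\sU)$. This polynomial
is divisible by $\sU^\nu$, so there the order is $\le C-\kappa\nu$. Put
$$
\rho=\rho_{\ell_1}\cdots\rho_{\ell_m},\qquad
h=\sum_j\rho_{\ell_1}\cdots\rho_{\ell_{j-1}}h_{\ell_j}.
$$
Then $1-\rho=dh+hd$, and $h$ has order $\le C$ in the $i$-th cusp. In total
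degree $<m$, every component has degree zero in some factor. So in these
degrees $\rho$ has order $\le C-\kappa\nu$ in the $i$-th cusp.

Next we pass to $Y$. Let $\chi_i$ be a smooth function on $Y$ with bounded
derivatives which is $0$ for $a_i\le t$ and $1$ for $a_i\ge t+1$. One gets it
by mollifying a function of the Lipschitz function $a_i$. Let $t$ be large in
terms of $\nu$. By Lemma \ref{sheet} there is a $\bG(\Q)$-equivariant matrix
$\tilde h_i$ over $\CR$ which vanishes for $a_i\le t$ and has the same
coefficients as $\chi_ih$ at $i$-reduced points. It has order $\le C$
everywhere, and so does
$$
\tilde\rho_i=1-d\tilde h_i-\tilde h_id .
$$
Again by Lemma \ref{sheet}, $\tilde\rho_i$ has the same coefficients as
$\rho$ at $i$-reduced points with $a_i$ large. So in degrees $<m$ it has order
$\le C-\kappa\nu$ wherever $a_i$ is large.

Now let $E=\tilde\rho_1\cdots\tilde\rho_n$. This is a chain map homotopic to
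the identity, so $1-E=d\tilde h+\tilde hd$ with a $\bG(\Q)$-equivariant
matrix $\tilde h$ over $\CR$. Outside a large compact subset of $Y$ some
$a_i(g)$ is large. It stays large at all points which occur in evaluating $E$
at $g$, since they are bounded translates of $g$. So in degrees $<m$ the
order of $E$ at $g$ is $\le nC-\kappa\nu$. Choose $\nu$ so that this is
$\le-1$. By Lemma \ref{neumann}, $1-E$ is bijective on $\CK^p(\CQ)$ for $p<m$.

Let $f\in\CK^p(\CQ)$ be a cocycle with $p<m-1$, and write $f=(1-E)f'$. Then
$(1-E)df'=0$, hence $df'=0$, and $f=d\tilde hf'$.
\qed

\section{Pseudoconcavity}

By Theorem \ref{hecke}(ii), Theorem \ref{main} is a consequence of the
following finiteness theorem.

\begin{theorem}\label{finite}
The space $H^p(\Ga,V^{\max})$ is finite dimensional for $p<q(V)-1$.
\end{theorem}

Fix a positive integer $q\le q(V)$. The complex $C^\bullet(\CE)$ is the
complex of global sections of a complex $\CF$ on $Y$. Here $\CF^p$ is the
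sheaf of smooth sections of the vector bundle attached to $W_p^*$, and the
differentials $d$ are locally invariant differential operators.

Let $z$ be a non-constant polynomial in the Casimir element which kills
$\tilde V$. It is homotopic to zero on the projective resolution. So on $\CF$
we have
\begin{equation}\label{casimir}
z=d\delta+\delta d
\end{equation}
with locally invariant differential operators $\delta$. On each bundle $z$ is
elliptic with analytic coefficients. So it is bijective on the sheaf of
hyperfunction sections modulo smooth ones. By (\ref{casimir}), $\CF$ is
therefore quasi-isomorphic to the same complex with hyperfunction sections.

Passing to associated bundles turns the resolution of $\tilde V$ into a
locally free resolution of a coherent $\CD$-module $\CM$, as in \cite{KS}.
Thus $\CF\cong R{\cal H}om_\CD(\CM,\CB)$, where $\CB$ is the sheaf of
hyperfunctions. A $K$-stable good filtration of $\tilde V$ gives one of $\CM$.
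So the characteristic variety of $\CM$ has fiber $\AV$, when the tangent
space is identified with $\p_\R$ by an element of $G$. For $\zeta\in\AV$ we
have $\langle\zeta,\zeta\rangle=0$, and hence $|\Re\zeta|=|\Im\zeta|$. In
particular $\CM$ is elliptic.

Let $\phi$ be a real function on $Y$ with Riemannian Hessian $\phi''$. We
call it \emph{$q$-concave} at $x$ if $\nabla\phi(x)\ne0$ and, for each
$\zeta\in\AV$ with $\Re\zeta=\nabla\phi(x)$, the Hermitian form
$-\phi''(\bar w,w)$ is positive definite on a $q$-dimensional subspace of
$N_\zeta$.

\begin{proposition}\label{exhaust}
There is a real analytic function $\phi$ on $Y$ which tends to $+\infty$ at
infinity and is $q$-concave outside a compact set.
\end{proposition}

\prf
Identify $\a_0$ with its dual and let $\Xi$ be the convex hull of the
$\varpi_i$. It is compact and does not contain $0$. For $\Lambda\in\Xi$ let
$|\ad\Lambda|$ be the non-negative square root of $(\ad\Lambda)^2$ on $\p$.
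The Hermitian form $\langle|\ad\Lambda|\bar w,w\rangle$ is semidefinite, and
its rank on $N_\zeta$ is $\dim[\Lambda,N_\zeta]$.

We claim that there is an $\varepsilon>0$ such that $\phi$ is $q$-concave at
$x$ whenever
\begin{equation}\label{close}
|\nabla\phi(x)-\Lambda|<\varepsilon\quad\hbox{and}\quad
\big\|\phi''(x)+|\ad\Lambda|\big\|<\varepsilon
\quad\hbox{for some }\Lambda\in\Xi .
\end{equation}
Otherwise there is a sequence of counterexamples $\zeta_j$ with
$\varepsilon\to0$. It is bounded, since $|\Re\zeta_j|=|\Im\zeta_j|$. So a
subsequence tends to some $\zeta\in\AV$ with $\Re\zeta=\Lambda\in\Xi$. By the
definition of $q(V)$ there are $q$ polynomials vanishing on $\AV$ whose
gradients at $\zeta$ have a positive definite Gram matrix for $|\ad\Lambda|$.
Their gradients at $\zeta_j$ give a contradiction for large $j$.

Let $\theta\colon\R^n\to\R$ be the convolution of the maximum function with a
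smooth probability density on $[-1,1]^n$. Its first partial derivatives are
non-negative with sum $1$, and its second derivatives are bounded. It is
locally independent of $t_j$ where $t_j<\max_kt_k-2$. For large $R$ put
$$
\phi_0=R\,\theta(\bar u_1/R,\dots,\bar u_n/R).
$$
Then $|\phi_0-\hgt|\le R$. Near a point $x$, the function $\phi_0$ depends
only on those $\bar u_j$ with $\bar u_j(x)\ge\hgt(x)-3R$. Call these indices
active.

Let $(\beta_k)$ be the basis of $\a_0$ dual to $(\varpi_k)$. Then
$$
\bar\sH=\hgt\cdot e-\sum_k(\hgt-\bar u_k)\beta_k,
$$
and $\alpha_j(\beta_k)\le0$ for $k\ne j$. So for active $j$ we have
$a_j(x)\ge\hgt(x)-3R\,\alpha_j(\beta_j)$, which is large outside a compact
set. Choose $g\in\Sie$ over $x$. By Lemma \ref{sheet}, $\bar u_j=u_j$ near $g$
for all active $j$. In particular $\phi_0$ is smooth at $x$.

Write the archimedean component of $g$ as $pk$ with $p\in P_0(\R)$, and use
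$p$ to identify $T_xY$ with $\p_\R$. For dominant $\Lambda\ne0$ the function
$-\langle\Lambda,\sH\rangle$ on $X$ is $|\Lambda|$ times a Busemann function of
the ray $\exp(t\Lambda)K$. At the origin it has gradient $-\Lambda$ and Hessian
$|\ad\Lambda|$. With $\Lambda=\sum_j(\partial_j\theta)\varpi_j\in\Xi$ the chain
rule gives
$$
\nabla\phi_0(x)=\Lambda,\qquad \phi_0''(x)=-|\ad\Lambda|+O(1/R).
$$
Fix $R$ so that (\ref{close}) holds with $\varepsilon/2$. Make $\phi_0$ smooth
on the remaining compact set. By the approximation theorem of Whitney and
Grauert there is a real analytic $\phi$ which is uniformly as close to
$\phi_0$ as we please, together with two derivatives.
\qed

We now quote two theorems of microlocal analysis. Let $(y,t)$ be analytic
coordinates and $Z=\{t\ge0\}$. Symbols are taken with respect to
$e^{i(\eta\cdot y+\tau t)}$, and
$\{f,g\}=\partial_\eta f\cdot\partial_yg-\partial_yf\cdot\partial_\eta g$. Let
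$\CC$ be the sheaf of microfunctions on the cosphere bundle
${\rm pr}\colon S^*\partial Z\to\partial Z$.

\medskip\noindent
{\bf (A)} (Kashiwara--Kawai \cite[Theorem 1]{KK}.) \emph{For an elliptic
coherent $\CD$-module $\CM$ there is a coherent system $\CN$ of
microdifferential equations near $S^*\partial Z$ with
$$
R\Ga_ZR{\cal H}om(\CM,\CB)|_{\partial Z}\ \cong\
R\,{\rm pr}_*R{\cal H}om(\CN,\CC)[-1].
$$
Its support consists of the $(y,\eta)$ such that $(y,0;\eta,\tau)$ is
characteristic for $\CM$ for some $\tau$ with $\Im\tau<0$.}

\medskip\noindent
{\bf (B)} (Sato--Kawai--Kashiwara \cite[Ch.~III, Theorem 2.3.10]{SKK}; see
also \cite{K}.) \emph{Let $g_1,\dots,g_k$ be homogeneous holomorphic functions
near a real covector $(y,\eta)$ which vanish on the support of a coherent
microdifferential system $\CN$. If the matrix $\frac1i\{\bar g_a,g_b\}$ is
positive definite at $(y,\eta)$, then ${\cal E}xt^j(\CN,\CC)$ vanishes at this
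point for $j<k$.}

\medskip
The sign in (B) is that of the operator $\partial_1+iy_1\partial_2$ at $y_1=0$,
$\eta_1=0$, $\eta_2>0$, which is injective on microfunctions. The support need
not be smooth. (Its ideal is closed under Poisson brackets. So Darboux's
theorem, applied to one $g_a$ after the other, makes them commute without
changing the span of their differentials at the point. The support then lies
in an involutive submanifold with definite Levi form.)

\begin{proposition}\label{local}
Let $\phi$ be analytic and $q$-concave at $x$, and let $Z=\{\phi\ge\phi(x)\}$.
Then the stalk $(R\Ga_Z\CF)_x$ has no cohomology in degrees $<q$.
\end{proposition}

\prf
Take coordinates with $t=\phi-\phi(x)$. By (A) it suffices to show that
${\cal E}xt^j(\CN,\CC)=0$ for $j<q-1$ at every real point $(x,\eta^0)$ of the
support of $\CN$.

The symbol of the Laplacian vanishes on the characteristic variety of $\CM$.
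For $\eta$ near $\eta^0$ it has exactly one root $\tau(y,\eta)$ with negative
imaginary part. This root is holomorphic and homogeneous. The covector
$\xi^0=(\eta^0,\tau(x,\eta^0))$ is therefore characteristic. After scaling,
$\xi^0=\vartheta^0-i\,d\phi(x)$ with $\vartheta^0$ real. Thus
$\zeta=i\xi^0\in\AV$ has real part $\nabla\phi(x)$, and $N_\zeta=N_{\xi^0}$.

By $q$-concavity there are $w_1,\dots,w_{q-1}\in N_\zeta$ with $d\phi(w_a)=0$
such that the matrix $-\phi''(\bar w_a,w_b)$ is positive definite. Choose
polynomials $f_a$ vanishing on $\AV$ with gradient $w_a$ at $\xi^0$. We may
take them homogeneous, by multiplying their homogeneous components by powers
of a linear form which is $1$ at $\xi^0$. Extend $f_a$ to the cotangent bundle
near $x$ by the transvections along geodesics through $x$. The extension is
analytic and vanishes on the characteristic variety. In normal coordinates
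its first derivatives in the base variables vanish at $x$.

On the real cotangent bundle put
$f_a^\phi(x',\vartheta)=f_a(x',\vartheta-i\,d\phi(x'))$. In normal coordinates
its derivative at $(x,\vartheta^0)$ is $w_a$ in the fiber and $-i\phi''w_a$ in
the base. Hence at this point
$$
\frac1i\big\{\overline{f_a^\phi},f_b^\phi\big\}=-2\,\phi''(\bar w_a,w_b).
$$

The functions $g_a(y,\eta)=f_a(y,0;\eta,\tau(y,\eta))$ are homogeneous and
vanish on the support of $\CN$. We have
$\partial_\tau f_a(x,\xi^0)=d\phi(w_a)=0$. So at $(x,\eta^0)$ the derivatives
of $g_a$ in $y$ and $\eta$ are those of $f_a$. Now compute the bracket above in
the coordinates $(y,t)$, in which $d\phi=dt$ is constant. Its $(t,\tau)$-terms
vanish for the same reason, so it equals $\frac1i\{\bar g_a,g_b\}$. This
matrix is therefore positive definite, and (B) applies with $k=q-1$.
\qed

\noindent{\bf Proof of Theorem \ref{finite}: }
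Take $\phi$ from Proposition \ref{exhaust} and put $Y_t=\{\phi<t\}$. Let $\phi$
be $q$-concave on $\{\phi>t_1\}$. We first show that the restriction
\begin{equation}\label{restr}
H^p(Y_{t'},\CF)\to H^p(Y_t,\CF),\qquad t_1<t<t'\le\infty,
\end{equation}
is bijective for $p<q-1$. Since $\phi$ is proper, there is an exact triangle
$$
R\Ga\big(\phi^{-1}(t),R\Ga_{\{\phi\ge t\}}\CF\big)\to
R\Ga(\{\phi\le t\},\CF)\to R\Ga(Y_t,\CF),
$$
and the middle term has cohomology $\varinjlim_{t'>t}H^\bullet(Y_{t'},\CF)$. By
Proposition \ref{local} the first term lies in degrees $\ge q$. So
$\varinjlim_{t'>t}H^p(Y_{t'},\CF)\to H^p(Y_t,\CF)$ is bijective for $p<q-1$. If
(\ref{restr}) is bijective in degree $p-1$, then the Mittag-Leffler condition
gives $H^p(Y_t,\CF)=\varprojlim_{t''<t}H^p(Y_{t''},\CF)$, also for $t=\infty$.
A projective system indexed by an interval which has both continuity
properties is constant \cite[Propositions 1.12.6 and 2.7.1]{KSch}. So the
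claim follows by induction on $p$.

Now fix $t_1<t<t'<\infty$, and let $E$ be a parametrix of $z$ on each bundle
whose kernel is supported very close to the diagonal. As $z$ commutes with
$d$, the operator $dE-Ed$ is smoothing. For a cocycle $f$ on $Y_{t'}$,
(\ref{casimir}) gives
$$
f=d(\delta Ef)+Sf\quad\hbox{on }Y_t,\qquad S=(1-zE)+\delta(dE-Ed).
$$
The operator $S$ is smoothing, and $Y_t$ is relatively compact in $Y_{t'}$. So
$S$ is a compact operator $Z^p(Y_{t'})\to Z^p(Y_t)$ between the Fr\'echet spaces
of cocycles, and it induces (\ref{restr}). For $p<q-1$ the map
$$
Z^p(Y_{t'})\oplus\CF^{p-1}(Y_t)\to Z^p(Y_t),\qquad (f,v)\mapsto Sf+dv,
$$
is therefore surjective. By Schwartz's theorem on compact perturbations of
surjections, the image of $d$ has finite codimension. So
$H^p(Y,\CF)\cong H^p(Y_t,\CF)$ is finite dimensional. This proves Theorem
\ref{finite}, and with it Theorem \ref{main}.
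\qed

\section{The Levi rank}

We verify the bounds for $q(V)$ announced in the introduction.

\begin{proposition}\label{rank}
\begin{enumerate}
\item[\rm(i)] One always has $q(V)\ge s$. If one simple factor of $G$ acts on
$V$ through a finite dimensional tensor factor, then $q(V)=\infty$.
\item[\rm(ii)] Let $X$ be Hermitian and let $\AV$ lie in $\p^+$ or in $\p^-$.
Then $q(V)$ is at least the codimension of the boundary in the Baily--Borel
compactification of $Y$.
\item[\rm(iii)] Let $\bG=\SL_n$ over $\Q$, $n\ge3$, and let $V^{\max}$ be the
space of hyperfunction sections of a homogeneous line bundle on
${\mathbb P}^{n-1}(\R)$. Then $q(V)\ge n-1$.
\end{enumerate}
\end{proposition}

\prf
Let $0\ne\zeta\in\AV$ with $\Lambda=\Re\zeta\in\a_0$.

(i) The group $G$ is a product of $s$ simple factors, and $\a_0$ embeds
diagonally. So all components $\Lambda_v$ are non-zero. This is impossible if
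$\AV$ has zero projection to one factor, which gives the second claim. In
general, the Killing form of the $v$-th factor vanishes on $\AV$, so the
component $\zeta_v$ lies in $N_\zeta$. If $[\Lambda,\zeta_v]$ were zero, the
real and imaginary parts of $\zeta_v$ would commute. Then $\zeta_v$ would be
both semisimple and nilpotent, contradicting $\Lambda_v\ne0$. So the $s$
brackets $[\Lambda,\zeta_v]$ are linearly independent.

(ii) Say $\AV\subset\p^+$. As $\p^+$ is isotropic, $N_\zeta\supset\p^+$. The
centralizer of $\Lambda$ in $\p^+$ is the tangent space of the boundary
component which contains $\lim_{t\to\infty}\exp(t\Lambda)K$. This component is
rational because $\Lambda\in\a_0$, see \cite[\S\S2, 3]{BB}. So
$\dim[\Lambda,\p^+]$ is the codimension of a rational boundary component.

(iii) The module $\tilde V$ consists of homogeneous functions on
$\R^n\smallsetminus\{0\}$, on which the elementary matrices act through the
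operators $x_j\partial_k$. The $2\times2$ minors of these are linear
combinations of the $x_j\partial_k$. So $\AV$ lies in the cone of symmetric
matrices $vv^t$ with $v^tv=0$. Up to $K$ and a positive scalar we may assume
$v=e_1+ie_n$, so that $\Lambda={\rm diag}(1,0,\dots,0,-1)$. The cone is smooth
at $\zeta=vv^t$, with tangent space $\{vw^t+wv^t:w^tv=0\}$. Its orthogonal
complement lies in $N_\zeta$. It contains $\zeta$ and the matrices
$ve_j^t+e_jv^t$ for $1<j<n$. Their $n-1$ brackets with $\Lambda$ are linearly
independent.
\qed

We finish with the proof of Theorem \ref{units}. Part (i) follows from Theorem
\ref{main} and Proposition \ref{rank}(i).

Let ${\mathbb D}=\C[D_1,\dots,D_r]$ be the algebra of invariant differential
operators on $X$, and let $\chi$ be its character on the spherical vector of
$\tilde\pi$. The module $U(\g)/U(\g)\k$ is free over ${\mathbb D}$, and its
specialization at $\chi$ is $\tilde\pi_K$ \cite{Kos,KR}. So the Koszul complex of
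the $D_j-\chi(D_j)$ is a projective resolution of $\tilde\pi_K$. It follows that
$H^\bullet(\Ga,\pi^{-\omega})$ and $H^\bullet_\aut(\Ga,\pi_K)$ are the Koszul
cohomology of these $r$ operators on $C^\infty(Y)$ and on $\CA^K$ respectively.

The cusp forms are a direct summand of $\CA^K$, and they are a direct sum of
joint eigenspaces. Let $S_\chi$ be the one belonging to $\chi$. The cusp forms
then contribute $\bigwedge^p\C^r\otimes S_\chi$ to $H^p_\aut$. Under the
hypothesis of (ii) the complement has no generalized $\chi$-eigenvector and
contributes nothing, and $\dim S_\chi=N_\Ga(\tilde\pi)=N_\Ga(\pi)$. So (ii)
follows from (i).

In the situation of (iii) we have $S_\chi\ne0$, and hence $H^r_\aut\ne0$. On the
other hand $H^r(\Ga,\pi^{-\omega})$ is a quotient of the cokernel of
$\Delta-\chi(\Delta)$ on $C^\infty(Y)$. This cokernel is zero by Malgrange's
theorem \cite{M}, since the operator is elliptic with analytic coefficients and
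$Y$ is connected and not compact. So $\iota^r$ is not injective, and Theorem
\ref{hecke}(ii) gives $c\le r-1$. By (i) we have $c\ge s-1$. For $r=s$ we
conclude that $c=s-1$.
\qed

\end{document}
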